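\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dd}{\mathrm{d}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Depinning in first-passage percolation]{A depinning transition for Riemannian first-passage percolation with a columnar defect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A columnar defect in first-passage percolation is a line along which the passage times are reduced by a factor $1-\epsilon$. The \emph{slow bond problem} asks whether an arbitrarily weak defect changes the time constant. Basu, Sidoravicius and Sly~\cite{BSS14} showed that it does in two exactly solvable planar last-passage models. In higher dimensions the physics literature predicts the opposite answer.

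We prove this prediction for Riemannian first-passage percolation in every dimension $d\geq 6$. The critical strength of the defect is strictly positive, and the gain from a sufficiently weak defect is bounded in expectation, uniformly in the endpoints. The same holds in every dimension for any defect whose growth exponent is less than $(d-1)/4$. Nothing is assumed about the limit shape or the strength of the disorder. The main tool is a \emph{multi-point bound} on the probability that an almost optimal path visits prescribed locations, which we obtain by deforming the environment on many scales.
\end{abstract}

\maketitle

\section{Introduction and main results}
\label{S1}

\subsection{Notation}
\label{S1.1}

Fix $d\geq 2$, and write $B(z,r)$ for the closed Euclidean ball in $\R^d$ with centre $z$ and radius $r$. The model has two ingredients:
\begin{itemize}
\item a smooth function $K\colon\R^d\to[0,\infty)$, supported in $B(0,1)$, with integral $1$;
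\item a strictly increasing $C^2$ function $F\colon\R\to[1,\Lambda]$, where $1<\Lambda<\infty$, with $F'$ and $F''$ bounded.
\end{itemize}
Let $W$ be white noise on $\R^d$, viewed as a random distribution with law $\P$. The \emph{environment} is
\begin{equation}
\omega(w)=F(U(w)),\qquad U(w)=\langle W,K(w-\cdot)\rangle,\qquad w\in\R^d.
\end{equation}
A \emph{path} is a rectifiable curve, parametrised by arc length. The \emph{cost} of a path $\gamma$ from $x$ to $y$, the \emph{passage time} from $x$ to $y$, and the \emph{excess} of $\gamma$ are
\begin{equation}
L(\gamma)=\int_\gamma\omega\,\dd s,\qquad
T(x,y)=\inf_{\gamma'\colon x\to y}L(\gamma'),\qquad
\Delta(\gamma)=L(\gamma)-T(x,y).
\end{equation}
A path with zero excess is a \emph{geodesic}. We write $L(\gamma;W)$, and so on, when the noise needs to be displayed. This is \emph{Riemannian first-passage percolation} (see LaGatta and Wehr~\cite{LW10}, and Basu, Sidoravicius and Sly~\cite{BSS23}). We do not require $K$ to be radial.

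A \emph{defect} is a deterministic set $\Sigma\subset\Z^d$. Put $Q_z=z+[-\frac12,\frac12]^d$ and
\begin{equation}
\omega_\epsilon=(1-\epsilon 1_D)\,\omega,\qquad D=\bigcup_{z\in\Sigma}Q_z,\qquad \epsilon\in[0,1).
\end{equation}
Replacing $\omega$ by $\omega_\epsilon$ defines $L_\epsilon$, $T_\epsilon$ and \emph{$\epsilon$-geodesics}. The \emph{columnar defect} is $\Sigma=\Z e_1$. For this choice Kingman's theorem~\cite{K68} gives a deterministic \emph{time constant}
\begin{equation}
\mu(\epsilon)=\lim_{n\to\infty}\frac1n\,T_\epsilon(0,ne_1)\qquad\text{a.s.\ and in }L^1.
\end{equation}
It is non-increasing in $\epsilon$, and the \emph{critical strength} is
\begin{equation}
\epsilon_c=\sup\{\epsilon\in[0,1)\colon\mu(\epsilon)=\mu(0)\}.
\end{equation}

\subsection{Depinning and delocalisation}
\label{S1.2}

The question whether $\epsilon_c>0$ goes back to the work of Janowsky and Lebowitz~\cite{JL92} on the exclusion process with a slow bond. For Poissonian and exponential last-passage percolation in the plane, Basu, Sidoravicius and Sly~\cite{BSS14} proved that the critical strength is zero, using estimates that come from exact solvability. Columnar defects in undirected first-passage percolation were considered by Ahlberg, Damron and Sidoravicius~\cite{ADS16}. With two or more transverse directions, a strictly positive threshold is predicted by Tang and Lyuksyutov~\cite{TL93}, Balents and Kardar~\cite{BK94}, and Hwa and Nattermann~\cite{HN95}. We know of no earlier proof of this prediction for a model of undirected first-passage percolation.

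\begin{theorem}[{\bf Depinning transition}]
\label{thm:column}
For the columnar defect in dimension $d\geq6$, we have $0<\epsilon_c<1$.
\end{theorem}

The proof uses only the volume growth of the defect, and it also describes the geodesics.

\begin{theorem}[{\bf Irrelevance of thin defects}]
\label{thm:thin}
Let $d\geq2$ and $0\leq m<(d-1)/4$. Suppose that
\begin{equation}
\label{eq:growth}
|\Sigma\cap B(z,R)|\leq C_\Sigma R^m\qquad\forall\,z\in\R^d,\ R\geq1.
\end{equation}
For every $0<\zeta<(d-1)/4-m$ there are $\epsilon_0,c,C>0$ such that the following hold for all $\epsilon\in[0,\epsilon_0]$, $x,y\in\R^d$ and $t\geq1$.
\begin{itemize}
\item[(a)] The probability that some $\epsilon$-geodesic from $x$ to $y$ meets at least $t$ of the cubes $Q_z$, $z\in\Sigma$, is at most $Ce^{-ct}$.
\item[(b)] The probability that some $\epsilon$-geodesic from $x$ to $y$ meets a cube $Q_z$ with $z\in\Sigma$ and $|z-x|\wedge|z-y|\geq t$ is at most $Ct^{-\zeta}$.
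\item[(c)] $0\leq\E[T(x,y)-T_\epsilon(x,y)]\leq C\epsilon$.
\end{itemize}
\end{theorem}

Both theorems follow from an estimate for the model without defect. Its statement needs two notions.

\begin{definition}
\label{def:skeleton}
{\rm (a)} A path $\gamma$ is $\lambda$-regular if $|s-t|\leq\lambda|\gamma(s)-\gamma(t)|$ for all $s,t$.\\
{\rm (b)} Fix $x,y\in\R^d$ and an integer $J\geq2$. A $J$-skeleton is a sequence $S=(z_i,j_i)_{i=1}^k$, $k\geq1$, of points $z_i\in\R^d$ and integer levels $j_1\geq\dots\geq j_k\geq J$ such that
\begin{equation}
\label{eq:sep}
|z_i-w|\geq2^{j_i}\qquad\forall\,w\in\{x,y,z_1,\dots,z_{i-1}\},\quad 1\leq i\leq k.
\end{equation}
A loose $J$-skeleton is defined in the same way, with $2^{j_i-1}$ in place of $2^{j_i}$. In both cases the weight of $S$ is $H=H(S)=\sum_{i=1}^kj_i$.
\end{definition}

Let $\cA_S(\lambda,\rho,\delta)$ be the event that there is a $\lambda$-regular path $\Gamma$ from $x$ to $y$ that meets every ball $B(z_i,\rho)$ and satisfies $\Delta(\Gamma)\leq\delta H$.

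\begin{theorem}[{\bf Multi-point bound}]
\label{thm:multi}
Let $d\geq2$, $0<\theta<(d-1)/4$ and $\lambda,\rho\geq1$. There are $\delta>0$ and $J$ such that, for all $x,y\in\R^d$ and all $J$-skeletons $S$,
\begin{equation}
\P\big(\cA_S(\lambda,\rho,\delta)\big)\leq2^{-\theta H(S)}.
\end{equation}
\end{theorem}

\noindent
{\bf Remark:} The case $k=1$ shows that a geodesic from $x$ to $y$ meets $B(z,1)$ with probability at most $C(|z-x|\wedge|z-y|)^{-\theta}$. For the present model this is a quantitative answer, in every dimension, to the midpoint problem of Benjamini, Kalai and Schramm~\cite{BKS03}. For results on the lattice, see Dembin, Elboim and Peled~\cite{DEP24,DEP25}.

\medskip\noindent
{\bf Remark:} We do not expect the exponent $(d-1)/4$ to be optimal. It comes from the square-root bound on fluctuations in Lemma~\ref{lem:conc}. Our proof does not cover the columnar defect in $d=3,4,5$, where $\epsilon_c>0$ is also predicted. Nor does it cover i.i.d.\ weights on $\Z^d$, because it uses the invariance of the noise under volume-preserving diffeomorphisms.

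\medskip\noindent
{\bf Remark:} Several of our tools have precedents. Averaging a deformation with its opposite is the Mermin--Wagner argument in the form given by Pfister~\cite{P81}. Bakhtin and Dow~\cite{BD24} use shears of the environment, with second-derivative bounds on the cost of a sheared path, to prove differentiability of limit shapes. Dembin, Elboim, Hadas and Peled~\cite{DEHP24} combine law-preserving shifts with concentration to study minimal surfaces. Modification of the environment along a geodesic goes back to van den Berg and Kesten~\cite{BK93}, and perturbations along a path are also used in \cite{DEP24}. Our contribution is to localise the deformations and to control their combined effect, over all scales, on events of probability exponentially small in $H$.

\subsection{Outline}
\label{S1.3}

Section~\ref{S2} contains basic facts and the construction of local deformations. In Section~\ref{S3} we show that a skeleton point of level $j$ can be displaced at random over a distance of almost $2^{j/4}$, while a path through the skeleton remains almost optimal. In Section~\ref{S4} we show that an almost optimal path is unlikely to visit the displaced skeleton, which gives Theorem~\ref{thm:multi}. In Section~\ref{S5} we sum over skeletons inside the defect and obtain Theorems~\ref{thm:column} and~\ref{thm:thin}.

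\section{Basic facts and local deformations}
\label{S2}

\subsection{Basic facts}
\label{S2.1}

The constants $c,C\in(0,\infty)$ may change from line to line. They may depend on $d,K,F$ and on parameters such as $\lambda$ and $\rho$, but never on endpoints, skeletons, or the balls in which deformations take place.

Since $\omega_\epsilon$ is lower semi-continuous and bounded away from $0$ and $\infty$, the Arzel\`a--Ascoli theorem shows that $\epsilon$-geodesics exist for every realisation of $W$. The events that we define in terms of paths are projections of Borel sets, or complements of such projections, and so are universally measurable. We use three elementary facts.
\begin{itemize}
\item[(F1)] $T$ is $\Lambda$-Lipschitz in each argument. Geodesics are $\Lambda$-regular, and $\epsilon$-geodesics with $\epsilon\leq\frac12$ are $2\Lambda$-regular. (Compare with straight segments.)
\item[(F2)] The part of a $\lambda$-regular path that lies in a set of diameter $R$ is contained in a sub-arc of length at most $\lambda R$.
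\item[(F3)] The image of a $\lambda$-regular path under an $A$-bi-Lipschitz map is $A^2\lambda$-regular.
\end{itemize}

We also use two properties of Gaussian measures (see Bogachev~\cite[Chapters 2 and 4]{B98}). First, if $f$ is measurable and $|f(W+h)-f(W)|\leq\sigma\|h\|_2$ for all $W$ and all $h\in L^2(\R^d)$, then
\begin{equation}
\label{eq:gauss}
\P(|f-\E f|>t)\leq2e^{-t^2/(2\sigma^2)},\qquad t\geq0.
\end{equation}
Second, by the Cameron--Martin formula, the law of $W+h$ has density $\exp[\langle W,h\rangle-\frac12\|h\|_2^2]$ with respect to $\P$. H\"older's inequality therefore gives, for every event $\cB$ and every $\eta\in(0,1)$,
\begin{equation}
\label{eq:CM}
\P(W+h\in\cB)\leq e^{\|h\|_2^2/(2\eta)}\,\P(\cB)^{1-\eta}.
\end{equation}

\begin{lemma}
\label{lem:conc}
For all $p\neq q$ in $\R^d$ and $t\geq0$,
\begin{equation}
\P\big(|T(p,q)-\E T(p,q)|>t\big)\leq2e^{-ct^2/|p-q|}.
\end{equation}
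\end{lemma}

\begin{proof}
Adding $h$ to $W$ adds $K*h$ to $U$. Let $\gamma$ be a $\Lambda$-regular path from $p$ to $q$. By Cauchy--Schwarz and (F2),
\begin{equation}
\int_\gamma|K*h|^2\,\dd s\leq\|K\|_2^2\int_\gamma\Big(\int_{B(\gamma(s),1)}h^2\Big)\dd s\leq2\Lambda\|K\|_2^2\,\|h\|_2^2.
\end{equation}
Since $\gamma$ has length at most $\Lambda|p-q|$ and $F'$ is bounded, its cost changes by at most $C|p-q|^{1/2}\|h\|_2$. By (F1) the same is true for $T(p,q)$, and \eqref{eq:gauss} applies.
\end{proof}

\subsection{Local deformations}
\label{S2.2}

Let $\chi$ be a smooth function supported in $B(0,1)$ and equal to $1$ on $B(0,\frac12)$. For each $l\in\{1,\dots,d\}$ pick $l'\neq l$ and put
\begin{equation}
X_l(w)=\partial_{l'}\big(\chi(w)w_{l'}\big)\,e_l-\partial_l\big(\chi(w)w_{l'}\big)\,e_{l'}.
\end{equation}
This vector field is divergence-free, is supported in $B(0,1)$, and equals $e_l$ on $B(0,\frac12)$. For $u\in\R^d$, let $(\varphi^u_\tau)_{\tau\in\R}$ be the flow of $\sum_lu_lX_l$. For $z,v\in\R^d$ and $r\geq1$, define
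\begin{equation}
\Phi_v(w)=\Phi_{z,r,v}(w)=z+r\,\varphi_1^{v/r}\big((w-z)/r\big).
\end{equation}
Then $\Phi_v$ is a smooth volume-preserving diffeomorphism that equals the identity outside $B(z,r)$. Moreover, for a constant $C_0$,
\begin{equation}
\label{eq:Phi}
\Phi_v(z)=z+v\ \text{ if }|v|\leq r/2,\qquad
\|D\Phi_v\|_\infty\vee\|D\Phi_v^{-1}\|_\infty\leq e^{C_0|v|/r}.
\end{equation}

A smooth volume-preserving diffeomorphism $\Phi$ acts on the noise by
\begin{equation}
\langle\Phi W,f\rangle=\langle W,f\circ\Phi\rangle.
\end{equation}
Since $f\mapsto f\circ\Phi$ is an isometry of $L^2(\R^d)$, the noise $\Phi W$ again has law $\P$. The environments built from $W$ and from $\Phi_vW$ agree at all points $w$ with $|w-z|\geq r+1$. We say that a random variable is \emph{local in} $B$ if it depends only on the values $\langle W,f\rangle$ with $f$ supported in $B$.

The next lemma controls the cost when a path and the noise are deformed together.

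\begin{lemma}
\label{lem:second}
Let $z\in\R^d$, $r\geq1$ and $|u|=1$. There is a random variable $G\geq1$, local in $B(z,r+3)$, with
\begin{equation}
\label{eq:Gtail}
\P(G>t)\leq Cr^de^{-ct^2},\qquad t\geq0,
\end{equation}
such that, for every $\lambda\geq1$ and every $\lambda$-regular path $\gamma$, the function
\begin{equation}
\ell_\gamma(\tau)=L(\Phi_{\tau ru}\gamma;\Phi_{\tau ru}W),\qquad\tau\in[-1,1],
\end{equation}
is $C^2$ and satisfies $|\ell_\gamma''|\leq C\lambda rG^2$.
\end{lemma}

\begin{proof}
Take $z=0$, so that $\Phi_{\tau ru}(w)=r\varphi^u_\tau(w/r)$. Then
\begin{equation}
\label{eq:ell}
\ell_\gamma(\tau)=\int F\big(V(\tau,\gamma(s))\big)\,\big|D\varphi^u_\tau(\gamma(s)/r)\,\gamma'(s)\big|\,\dd s,
\end{equation}
where
\begin{equation}
V(\tau,w)=\big\langle W,K(\Xi(\tau,w,\cdot))\big\rangle,\qquad
\Xi(\tau,w,w')=r\big[\varphi^u_\tau(w/r)-\varphi^u_\tau(w'/r)\big].
\end{equation}
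By \eqref{eq:Phi}, $K(\Xi)$ vanishes unless $|w-w'|\leq e^{C_0}$. On this set, each partial derivative of $\Xi$ in $(\tau,w)$ is bounded uniformly in $r\geq1$, $|u|=1$ and $|\tau|\leq1$. Indeed, derivatives in $\tau$ alone are at most $C|w-w'|$, while each derivative in $w$ brings a factor $1/r$. Hence each partial derivative of $V$ has the form $\langle W,f\rangle$ with $\|f\|_2$ uniformly bounded.

By the Sobolev embedding, the suprema of $|\partial_\tau V|$ and $|\partial^2_\tau V|$ over the product of $[-1,1]$ and a unit cube have uniformly bounded expectations. By \eqref{eq:gauss} they have uniform Gaussian tails. A union bound over $Cr^d$ cubes gives \eqref{eq:Gtail} for
\begin{equation}
G=1+\sup_{|\tau|\leq1,\ |w|\leq r+1}\big(|\partial_\tau V(\tau,w)|+|\partial_\tau^2V(\tau,w)|\big),
\end{equation}
which is local in $B(0,r+3)$.

The integrand in \eqref{eq:ell} does not depend on $\tau$ when $|\gamma(s)|\geq r+1$. Elsewhere its second derivative is at most $CG^2$ in absolute value. Here we use that $F,F',F''$ are bounded, and that $D\varphi_\tau^u$ has a bounded inverse and bounded $\tau$-derivatives. Now apply (F2).
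\end{proof}

\section{Displacing a skeleton}
\label{S3}

In this section $\kappa\in(0,\frac14)$ is fixed. Section~\ref{S3.1} treats a single deformation, and Sections~\ref{S3.2}--\ref{S3.3} compose one deformation for each point of a skeleton.

\subsection{A single deformation}
\label{S3.1}

\begin{lemma}
\label{lem:one}
Fix $\lambda\geq1$. For $z\in\R^d$, $r\geq1$ and $|v|\leq r^\kappa$ there is a random variable $Y=Y_{z,r,v}(W)\geq0$, local in $B(z,6\Lambda r)$, with
\begin{equation}
\label{eq:Ytail}
\P(Y>t)\leq Cr^{2d}e^{-ct},\qquad t\geq0,
\end{equation}
such that every $\lambda$-regular path $\Gamma$ with endpoints $x,y\notin B(z,r+1)$ satisfies
\begin{equation}
\label{eq:one}
\tfrac12\Delta(\Phi_v\Gamma;\Phi_vW)+\tfrac12\Delta(\Phi_{-v}\Gamma;\Phi_{-v}W)\leq\Delta(\Gamma;W)+r^{\kappa-1/4}\,Y.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $v\neq0$. Write $v=\tau_0ru$ with $|u|=1$ and $0<\tau_0\leq r^{\kappa-1}$, and put $\tau_1=r^{-1/4}\geq\tau_0$. We treat the two terms of the excess separately.

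\medskip\noindent
{\bf 1.} By Lemma~\ref{lem:second},
\begin{equation}
\label{eq:cost}
\tfrac12\ell_\Gamma(\tau_0)+\tfrac12\ell_\Gamma(-\tau_0)\leq L(\Gamma;W)+Cr^{2\kappa-1}G^2.
\end{equation}

\medskip\noindent
{\bf 2.} For $p,q\in\partial B(z,r+1)$, put $f_{p,q}(\tau)=T(p,q;\Phi_{\tau ru}W)$, and let
\begin{equation}
\Omega=\sup_{p,q}\,\max_\pm|f_{p,q}(\pm\tau_1)-f_{p,q}(0)|.
\end{equation}
In any environment, a geodesic from $p$ to $q$ stays in $B(z,(1+\Lambda)(r+1))$. Hence $\Omega$ is local in $B(z,6\Lambda r)$. The law of $f_{p,q}(\tau)$ does not depend on $\tau$, and so neither does its mean. Lemma~\ref{lem:conc}, (F1) and a union bound over pairs from a $1$-net of the sphere give
\begin{equation}
\label{eq:Omega}
\P(\Omega>t\sqrt r)\leq Cr^{2d}e^{-ct^2},\qquad t\geq0.
\end{equation}

Next, $f_{p,q}(\tau)$ is the infimum of $\ell_\gamma(\tau)$ over the paths $\gamma$ from $p$ to $q$. By (F1), (F3) and \eqref{eq:Phi}, for all $|\tau|\leq1$ the infimum may be restricted to paths that are $\Lambda e^{2C_0}$-regular. Lemma~\ref{lem:second} therefore shows that, with $N=CrG^2$, the function
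\begin{equation}
\psi(\tau)=f_{p,q}(\tau)-f_{p,q}(0)-N\tau^2
\end{equation}
is concave on $[-1,1]$. Since $\psi(0)=0$, the ratio $\psi(\tau)/\tau$ is non-increasing in $\tau\neq0$. Thus $|\psi(\pm\tau_0)|\leq(\tau_0/\tau_1)(\Omega+N\tau_1^2)$, and
\begin{equation}
\label{eq:local}
|f_{p,q}(\pm\tau_0)-f_{p,q}(0)|\leq\frac{\tau_0}{\tau_1}\big(\Omega+2N\tau_1^2\big)
\leq r^{\kappa-1/4}\Big(\frac{\Omega}{\sqrt r}+CG^2\Big).
\end{equation}

\medskip\noindent
{\bf 3.} Take a geodesic from $x$ to $y$ for the noise $\Phi_{\pm v}W$. If it misses $B(z,r+1)$, then it has the same cost for $W$. Otherwise, let $p$ and $q$ be its first and last points in this ball, and replace the part between them by a geodesic for $W$. In both cases \eqref{eq:local} gives
\begin{equation}
\label{eq:global}
T(x,y;\Phi_{\pm v}W)\geq T(x,y;W)-r^{\kappa-1/4}\Big(\frac{\Omega}{\sqrt r}+CG^2\Big).
\end{equation}
Since $2\kappa-1\leq\kappa-\frac14$, the bounds \eqref{eq:cost} and \eqref{eq:global} yield \eqref{eq:one} with $Y=\Omega/\sqrt r+CG^2$. The tail bound follows from \eqref{eq:Gtail} and \eqref{eq:Omega}.
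\end{proof}

\subsection{Composition over scales}
\label{S3.2}

Let $S=(z_i,j_i)_{i=1}^k$ be a $J$-skeleton. Put
\begin{equation}
r(j)=\frac{2^j}{48\Lambda},\qquad r_i=r(j_i),\qquad a_i=r_i^\kappa.
\end{equation}
Let $v_1,\dots,v_k$ be independent of each other and of $W$, with $v_i$ uniform on $B(0,a_i)$. We denote their law by $\bP$ and the corresponding expectation by $\bE$. Starting from $\Psi_0=\mathrm{id}$, define
\begin{equation}
o_i=\Psi_{i-1}(z_i),\qquad\Psi_i=\Phi_{o_i,r_i,v_i}\circ\Psi_{i-1},\qquad1\leq i\leq k.
\end{equation}
The \emph{displaced skeleton} is $S'=(z_i',j_i)_{i=1}^k$, where $z_i'=\Psi_k(z_i)$. None of these objects depends on $W$, and $o_i$ is a function of $v_1,\dots,v_{i-1}$.

\begin{lemma}
\label{lem:geometry}
If $J$ is large enough, then the following hold for all values of $v_1,\dots,v_k$.
\begin{itemize}
\item[(a)] Each $\Psi_i$ is $2$-bi-Lipschitz and fixes $x$ and $y$. In particular, $S'$ is a loose $J$-skeleton.
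\item[(b)] The balls $B(o_i,6\Lambda r_i)$ avoid $x$ and $y$, and those of equal level are disjoint.
\item[(c)] $z_i'=o_i+v_i$ for all $i$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $J$ with $r(J)\geq4$ and $C_0\sum_{j\geq J}r(j)^{\kappa-1}\leq\log2$. Let $\Psi^{>j}$ be the composition of the maps of level larger than $j$. We show by downward induction on $j$ that $\Psi^{>j}$ fixes $x$ and $y$ and has bi-Lipschitz constant at most $\exp[C_0\sum_{j'>j}r(j')^{\kappa-1}]$.

Suppose that this holds for some $j\geq J$. By \eqref{eq:sep}, the images under $\Psi^{>j}$ of the points of level $j$ are at distance at least $2^{j-1}$ from each other, from $x$ and $y$, and from the images of the points of higher level. The balls of radius $6\Lambda r(j)=2^{j-3}$ around them are therefore disjoint, and contain none of these other points. It follows that $o_i=\Psi^{>j}(z_i)$ whenever $j_i=j$. It also follows that the maps of level $j$ have disjoint supports and fix $x$, $y$ and the images of the points of higher level. By \eqref{eq:Phi}, any composition of distinct maps of level $j$ has bi-Lipschitz constant at most $\exp[C_0r(j)^{\kappa-1}]$. This completes the induction and proves (a) and (b).

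Finally, $a_i\leq r_i/2$. Hence the $i$-th map sends $o_i$ to $o_i+v_i$, and all later maps fix this point.
\end{proof}

\subsection{The accumulated error}
\label{S3.3}

\begin{proposition}
\label{pr:displace}
Let $\lambda,\rho\geq1$ and $\delta>0$. If $J$ is large enough, then every $J$-skeleton $S$ satisfies
\begin{equation}
\P\big(\cA_S(\lambda,\rho,\delta)\big)\leq2^{-dH}+2\,\bE\Big[\P\big(\cA_{S'}(4\lambda,2\rho,4\delta)\big)\Big].
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:one} with $4\lambda$ in place of $\lambda$, and put
\begin{equation}
Y_i=Y_{o_i,r_i,v_i}(\Psi_{i-1}W),\qquad
\xi_j=r(j)^{\kappa-1/4}\sum_{i\colon j_i=j}Y_i,\qquad
\bar\xi=\bE\Big[\sum_{j\geq J}\xi_j\Big].
\end{equation}
Note that $\bar\xi$ is a function of $W$ alone. We first show that it is small, and then use it to bound the excess of the deformed path.

\medskip\noindent
{\bf 1.} Fix $v_1,\dots,v_k$. If $j_i=j$, then by Lemma~\ref{lem:geometry}(b) the noises $\Psi_{i-1}W$ and $\Psi^{>j}W$ agree on $B(o_i,6\Lambda r_i)$. The variables $Y_i$ of level $j$ are thus functions of the white noise $\Psi^{>j}W$ in disjoint balls, and so are independent under $\P$.

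By \eqref{eq:Ytail} there is a $c_1>0$ with $\E[e^{c_1Y_i}]\leq e^{Cj_i}$. Jensen's inequality gives
\begin{equation}
\label{eq:mgf}
\E[e^{sY_i}]\leq e^{Csj_i},\qquad0\leq s\leq c_1.
\end{equation}
Put $\beta=2d/\delta$. Since $\kappa<\frac14$, we can take $J$ so large that $\beta j^2r(j)^{\kappa-1/4}\leq c_1$ for all $j\geq J$. Different levels are dependent, but $\sum_{j\geq J}j^{-2}\leq1$, so H\"older's inequality and \eqref{eq:mgf} give
\begin{equation}
\E\Big[e^{\beta\sum_j\xi_j}\Big]\leq\prod_{j\geq J}\E\Big[e^{\beta j^2\xi_j}\Big]^{1/j^2}
\leq\exp\big[C\beta\,r(J)^{\kappa-1/4}H\big]\leq e^{\beta\delta H/2},
\end{equation}
again for $J$ large. Average over $v_1,\dots,v_k$ and use Jensen's inequality to get $\E[e^{\beta\bar\xi}]\leq e^{\beta\delta H/2}$. Therefore
\begin{equation}
\label{eq:xibar}
\P(\bar\xi>\delta H)\leq e^{-dH}\leq2^{-dH}.
\end{equation}

\medskip\noindent
{\bf 2.} Now fix $W\in\cA_S(\lambda,\rho,\delta)$ with $\bar\xi\leq\delta H$, and let $\Gamma$ be a path that realises the event. By Lemma~\ref{lem:geometry}(a) and (F3), each $\Psi_i\Gamma$ is a $4\lambda$-regular path from $x$ to $y$. Put $\Delta_i=\Delta(\Psi_i\Gamma;\Psi_iW)\geq0$. Given $v_1,\dots,v_{i-1}$, the law of $v_i$ is symmetric. Hence \eqref{eq:one} gives
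\begin{equation}
\bE[\Delta_i]\leq\bE[\Delta_{i-1}]+r_i^{\kappa-1/4}\,\bE[Y_i].
\end{equation}
Summing over $i$, we find $\bE[\Delta_k]\leq\delta H+\bar\xi\leq2\delta H$, so that $\bP(\Delta_k\leq4\delta H)\geq\frac12$. Since $\Psi_k\Gamma$ meets every ball $B(z_i',2\rho)$, this means that
\begin{equation}
\bP\big(\Psi_kW\in\cA_{S'}(4\lambda,2\rho,4\delta)\big)\geq\tfrac12.
\end{equation}
Integrate over all such $W$. For fixed $v_1,\dots,v_k$ the noise $\Psi_kW$ has law $\P$, and so the claim follows from Fubini's theorem and \eqref{eq:xibar}.
\end{proof}

\section{Multi-point bound}
\label{S4}

A single geodesic is unlikely to pass close to the displaced skeleton. However, the event $\cA_{S'}$ concerns all almost optimal paths. Section~\ref{S4.1} reduces almost optimal paths to geodesics, Section~\ref{S4.2} treats geodesics, and Section~\ref{S4.3} combines the two.

\subsection{From almost optimal paths to geodesics}
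\label{S4.1}

For a loose skeleton $S$, let $\cB_S(\eta)$ be the event that \emph{every} geodesic $\gamma$ from $x$ to $y$ satisfies
\begin{equation}
\sum_{i\colon\gamma\cap B(z_i,2j_i)\neq\emptyset}j_i\geq(1-3\eta)H.
\end{equation}

\begin{lemma}
\label{lem:boost}
Let $\lambda,\rho\geq1$ and $\eta\in(0,\frac14)$. There are $\delta>0$ and $J$ such that every loose $J$-skeleton $S$ satisfies
\begin{equation}
\P\big(\cA_S(\lambda,\rho,\delta)\big)\leq2^{\eta H}\Big(2^{-dH}+\P\big(\cB_S(\eta)\big)^{1-\eta}\Big).
\end{equation}
\end{lemma}

\begin{proof}
We lower the environment in short tubes around the almost optimal path, and show that the new geodesics visit most of these tubes. Parameters $\alpha$, $M$, $\delta$ and $J$ are chosen in this order.

\medskip\noindent
{\bf 1. Patterns.} Let $\alpha\in(0,1]$, $n_i=\lceil\alpha j_i\rceil$ and $b=2+\sqrt d$. We take $J\geq1/\alpha$, so that $n_i\leq j_i$ and $n_i+1\leq3\alpha j_i$. A \emph{pattern} consists of a set $I\subset\{1,\dots,k\}$ and, for each $i\in I$, points $p_{i,0},\dots,p_{i,n_i}\in\Z^d$ with
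\begin{equation}
|p_{i,0}-z_i|\leq\rho+\sqrt d,\qquad|p_{i,s+1}-p_{i,s}|\leq1+\sqrt d.
\end{equation}
Given a pattern, let $\Pi$ be the set of all its points, so that $|\Pi|\leq3\alpha H$. Let $h$ equal $-1$ on $\bigcup_{p\in\Pi}B(p,b)$ and $0$ elsewhere. There is a $C_1=C_1(d,\rho)$ such that the number of patterns is at most $e^{C_1\alpha H}$ and such that $\|h\|_2^2\leq C_1\alpha H$. Fix $\alpha$ so small that
\begin{equation}
\label{eq:alpha}
C_1\alpha\Big(1+\frac1{2\eta}\Big)\leq\eta\log2.
\end{equation}

\medskip\noindent
{\bf 2. Large values of the field.} Call $p\in\Z^d$ \emph{extreme} if $\sup_{B(p,b)}|U|>M$. This has a probability $\pi(M)$ that tends to $0$ as $M\to\infty$. Call a pattern \emph{bad} if $\Pi$ contains at least $\eta\alpha H/(2b\lambda)$ extreme points.

Points at mutual distance larger than $2b+2$ are extreme independently, and every finite subset of $\Z^d$ contains a fraction $c$ of its points with this separation. Hence, for $M$ large enough, each fixed pattern is bad with probability at most
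\begin{equation}
\label{eq:bad}
2^{3\alpha H}\,\pi(M)^{c\eta\alpha H/(2b\lambda)}\leq2^{-dH}.
\end{equation}
Fix such an $M$, and put
\begin{equation}
\sigma=\min_{|s|\leq M}\big[F(s)-F(s-1)\big]>0,\qquad\delta=\tfrac12\sigma\eta\alpha.
\end{equation}

\medskip\noindent
{\bf 3. The pattern of a path.} Suppose that $\Gamma$ realises $\cA_S(\lambda,\rho,\delta)$. Pick $t_i$ with $\Gamma(t_i)\in B(z_i,\rho)$, and let $\Gamma_i$ be the restriction of $\Gamma$ to $[t_i,t_i+n_i]$. For $J$ large this arc is well defined, because $|z_i-y|\geq2^{j_i-1}$. Also, for $J$ large,
\begin{equation}
\label{eq:times}
|t_i-t_l|\geq2^{j_i-1}-2\rho\geq2^{j_i-2}>n_i\qquad\forall\,l<i.
\end{equation}
Let $I$ be the set of $i$ such that $t_i\notin[t_l,t_l+n_l]$ for all $l<i$. By \eqref{eq:times}, the intervals $[t_i,t_i+n_i]$, $i\in I$, are disjoint. Again by \eqref{eq:times}, for given $l$ and $j$ there are at most $n_l2^{2-j}$ indices $i>l$ with $j_i=j$ and $t_i\in[t_l,t_l+n_l]$. Hence, for $J$ large,
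\begin{equation}
\label{eq:discard}
\sum_{i\notin I}j_i\leq\sum_{l=1}^kn_l\sum_{j\geq J}j2^{2-j}\leq\eta H.
\end{equation}
For $i\in I$, let $p_{i,s}$ be a lattice point nearest to $\Gamma(t_i+s)$. This defines a pattern. We claim that
\begin{equation}
\label{eq:claim}
\text{if this pattern is not bad, then }W+h\in\cB_S(\eta).
\end{equation}

\medskip\noindent
{\bf 4. Comparison of gains.} Write $\omega^*,L^*,T^*$ for the quantities built from $W+h$, and put $O_i=\bigcup_sB(p_{i,s},b+1)$ for $i\in I$. The assumptions on $K$ and $F$ imply that
\begin{equation}
\label{eq:omegastar}
\omega^*\leq\omega\ \text{ on }\R^d,\qquad
\omega^*=\omega\ \text{ off }\bigcup_{i\in I}O_i,\qquad
\omega^*=F(U-1)\ \text{ on }\bigcup_{i\in I}\Gamma_i.
\end{equation}
Every point of $O_i$ is within distance $2b$ of $\Gamma_i$. In particular, $O_i\subset B(z_i,2j_i)$ when $J\geq\rho+2b$. Define the \emph{gain} along $\Gamma_i$ by
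\begin{equation}
g_i=L(\Gamma_i)-T^*\big(\Gamma(t_i),\Gamma(t_i+n_i)\big)\geq L(\Gamma_i)-L^*(\Gamma_i)\geq0.
\end{equation}
Since the arcs $\Gamma_i$, $i\in I$, are disjoint,
\begin{equation}
\label{eq:upper}
T^*(x,y)\leq L(\Gamma)-\sum_{i\in I}g_i.
\end{equation}

No other path can gain much more than $g_i$ from the tube $O_i$. To see this, let $p,q\in\Gamma_i$, and replace the sub-arc of $\Gamma_i$ between them by a geodesic for $\omega^*$. This sub-arc has cost at least $T(p,q)$ for $\omega$, so $g_i\geq T(p,q)-T^*(p,q)$. By (F1),
\begin{equation}
\label{eq:tube}
T(w,w')\leq T^*(w,w')+g_i+8\Lambda b\qquad\forall\,w,w'\in O_i.
\end{equation}

Let $\gamma^*$ be any geodesic from $x$ to $y$ for $\omega^*$, and let $I^*$ be the set of $i\in I$ for which it meets $O_i$. Follow $\gamma^*$ until it first lies in some tube $O_i$, and apply \eqref{eq:tube} between this point and the last visit of $\gamma^*$ to $O_i$. Continue from that last visit in the same way, using only tubes that have not been used before. Each tube is used at most once, and $\omega=\omega^*$ along the pieces in between. Therefore
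\begin{equation}
\label{eq:lower}
T(x,y)\leq T^*(x,y)+\sum_{i\in I^*}(g_i+8\Lambda b).
\end{equation}
Combine \eqref{eq:upper} and \eqref{eq:lower} with $k\leq H/J$. For $J$ large, this gives
\begin{equation}
\label{eq:missed}
\sum_{i\in I\setminus I^*}g_i\leq\Delta(\Gamma)+8\Lambda bk\leq\sigma\eta\alpha H.
\end{equation}

\medskip\noindent
{\bf 5. Conclusion.} Suppose that the pattern is not bad. The arcs $\Gamma_i$, $i\in I$, are covered by the balls $B(p,b)$, $p\in\Pi$. By (F2), the part of these arcs on which $|U|>M$ has total length at most $\eta\alpha H$. Hence \eqref{eq:omegastar} gives
\begin{equation}
\sum_{i\in I\setminus I^*}g_i\geq\sigma\Big(\alpha\sum_{i\in I\setminus I^*}j_i-\eta\alpha H\Big).
\end{equation}
Comparing with \eqref{eq:missed}, we get $\sum_{i\in I\setminus I^*}j_i\leq2\eta H$. By \eqref{eq:discard} it follows that $\sum_{i\in I^*}j_i\geq(1-3\eta)H$, which proves \eqref{eq:claim}.

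Thus, on $\cA_S(\lambda,\rho,\delta)$, some pattern either is bad or satisfies $W+h\in\cB_S(\eta)$. A union bound over patterns, together with \eqref{eq:bad} and \eqref{eq:CM}, bounds the probability of this event by
\begin{equation}
e^{C_1\alpha H}\Big(2^{-dH}+e^{C_1\alpha H/(2\eta)}\,\P\big(\cB_S(\eta)\big)^{1-\eta}\Big).
\end{equation}
The lemma now follows from \eqref{eq:alpha}.
\end{proof}

\subsection{Geodesics miss the displaced skeleton}
\label{S4.2}

\begin{lemma}
\label{lem:hit}
Let $\kappa\in(0,\frac14)$ and $0<\eta<\kappa$, and put
\begin{equation}
\theta_1=\big((d-1)\kappa-\eta\big)(1-3\eta)-\eta.
\end{equation}
If $J$ is large enough, then every $J$-skeleton $S$ satisfies $\bE[\P(\cB_{S'}(\eta))]\leq2^{-\theta_1H}$.
\end{lemma}

\begin{proof}
Fix $W$ and one geodesic $\gamma$ from $x$ to $y$. By Lemma~\ref{lem:geometry}(c), $z_i'$ is a function of $v_1,\dots,v_i$, and given $v_1,\dots,v_{i-1}$ it is uniform on $B(o_i,a_i)$.

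Take $J$ so large that $2j_i\leq a_i$ for all $i$. By (F1) and (F2), the part of $\gamma$ in $B(o_i,2a_i)$ lies in an arc of length at most $4\Lambda a_i$. The $2j_i$-neighbourhood of this arc has volume at most $Ca_ij_i^{d-1}$. Hence, for $J$ large,
\begin{equation}
\bP\big(\gamma\cap B(z_i',2j_i)\neq\emptyset\mid v_1,\dots,v_{i-1}\big)
\leq C(j_i/a_i)^{d-1}\leq2^{-((d-1)\kappa-\eta)j_i}.
\end{equation}
Multiply these bounds over a set of indices of total weight at least $(1-3\eta)H$. There are at most $2^k\leq2^{\eta H}$ such sets when $J\geq1/\eta$. Thus $\bP(W\in\cB_{S'}(\eta))\leq2^{-\theta_1H}$, and it remains to integrate over $W$.
\end{proof}

\subsection{Proof of the multi-point bound}
\label{S4.3}

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
Choose $\kappa<\frac14$ with $(d-1)\kappa>\theta$. Then choose $\eta\in(0,\kappa)$ so small that
\begin{equation}
\theta_2=(1-\eta)\theta_1-\eta>\theta.
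\end{equation}
Apply Lemma~\ref{lem:boost} with parameters $(4\lambda,2\rho,\eta)$, and denote the resulting constant by $4\delta$. Take $J$ large enough for that lemma, for Proposition~\ref{pr:displace}, and for Lemmas~\ref{lem:geometry} and~\ref{lem:hit}. Since $S'$ is a loose $J$-skeleton of weight $H$, Jensen's inequality gives
\begin{equation}
\begin{aligned}
\P\big(\cA_S(\lambda,\rho,\delta)\big)
&\leq2^{-dH}+2^{1+\eta H}\Big(2^{-dH}+\big(\bE[\P(\cB_{S'}(\eta))]\big)^{1-\eta}\Big)\\
&\leq5\cdot2^{-\theta_2H}.
\end{aligned}
\end{equation}
Because $H\geq J$, the right-hand side is at most $2^{-\theta H}$ after a further increase of $J$.
\end{proof}

\section{Absence of pinning}
\label{S5}

In this section $\Sigma$ satisfies \eqref{eq:growth}. We encode the contacts of an $\epsilon$-geodesic with the defect by a skeleton, and compare the number of possible skeletons with the bound in Theorem~\ref{thm:multi}.

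\subsection{Counting skeletons}
\label{S5.1}

Write $S_j$ for the set of points of level $j$ in a skeleton $S$, and put
\begin{equation}
N_j=\{x,y\}\cup\bigcup_{j'\geq j}S_{j'}.
\end{equation}
We identify skeletons that have the same sets $S_j$, since they define the same event $\cA_S$. Call $S$ \emph{anchored} if, for every $j$, each point of $S_j$ belongs to $\Sigma$ and lies within distance $2^{j+1}$ of $N_{j+1}$.

\begin{lemma}
\label{lem:count}
Let $\theta'>m$. If $J$ is large enough, then for all $x,y\in\R^d$ the sum of $2^{-\theta'H(S)}$ over all anchored $J$-skeletons $S$ is at most $e^2$.
\end{lemma}

\begin{proof}
Define $u_J=0$ and
\begin{equation}
u_{j+1}=u_j+C_\Sigma2^{(j+1)m}\,2^{-\theta'j}e^{u_j},\qquad j\geq J.
\end{equation}
If $J$ is so large that $eC_\Sigma2^m\sum_{j\geq J}2^{-(\theta'-m)j}\leq1$, then $u_j\leq1$ for all $j$. Given $N_{j+1}$, the set $S_j$ is a subset of a set with at most $C_\Sigma2^{(j+1)m}|N_{j+1}|$ elements. Therefore
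\begin{equation}
\sum_{S_j}2^{-\theta'j|S_j|}\,e^{u_j|N_j|}
\leq e^{u_j|N_{j+1}|}\big(1+2^{-\theta'j}e^{u_j}\big)^{C_\Sigma2^{(j+1)m}|N_{j+1}|}
\leq e^{u_{j+1}|N_{j+1}|}.
\end{equation}
Restrict to skeletons whose levels are all less than $n$, and sum successively over $S_J,\dots,S_{n-1}$. The result is at most $e^{2u_n}\leq e^2$. Let $n\to\infty$.
\end{proof}

\subsection{Proof of the depinning results}
\label{S5.2}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
Pick $m<\theta'<\theta<(d-1)/4$ with $\theta-\theta'=\zeta$. Let $\delta$ and $J$ be given by Theorem~\ref{thm:multi} with $\lambda=2\Lambda$ and $\rho=\sqrt d$, and increase $J$ so that Lemma~\ref{lem:count} applies. Let $H^*$ be the supremum of $H(S)$ over the anchored $J$-skeletons $S$ for which $\cA_S(2\Lambda,\sqrt d,\delta)$ occurs, with $H^*=0$ if there are none. A union bound gives
\begin{equation}
\label{eq:Hstar}
\P(H^*\geq s)\leq e^2\,2^{-\zeta s},\qquad s>0.
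\end{equation}

Let $\epsilon\leq\frac12$, and let $\Gamma$ be an $\epsilon$-geodesic from $x$ to $y$. By (F1) it is $2\Lambda$-regular. Let $\cC$ be the finite set of $z\in\Sigma$ such that $\Gamma$ meets $Q_z$. Choose $n\geq J$ such that all points of $\cC$ are at distance less than $2^n$ from $x$, and put $S_j=\emptyset$ for $j\geq n$. For $j=n-1,\dots,J$ in turn, let $S_j$ be a maximal subset of $\cC$ whose points are at distance at least $2^j$ from each other and from $N_{j+1}$. By maximality,
\begin{equation}
\label{eq:cover}
\operatorname{dist}(z,N_j)<2^j\qquad\forall\,z\in\cC,\ j\geq J.
\end{equation}
Hence the sets $S_j$ either are all empty or form an anchored $J$-skeleton $S$. Put $H=\sum_jj|S_j|$. From \eqref{eq:cover} with $j=J$, and from \eqref{eq:growth}, we get
\begin{equation}
\label{eq:contacts}
|\cC|\leq C_\Sigma2^{Jm}(H+2).
\end{equation}

By (F2), the length of $\Gamma$ in each cube is at most $2\Lambda\sqrt d$. Since
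\begin{equation}
L_\epsilon(\Gamma)=T_\epsilon(x,y)\leq T(x,y)\leq L(\Gamma),
\end{equation}
it follows that, with $C_2=2\Lambda^2\sqrt d\,C_\Sigma2^{Jm}$,
\begin{equation}
\label{eq:gain}
\Delta(\Gamma)+\big[T(x,y)-T_\epsilon(x,y)\big]=L(\Gamma)-L_\epsilon(\Gamma)\leq\epsilon C_2(H+2),
\end{equation}
where both terms on the left are non-negative.

Put $\epsilon_0=\frac12\wedge\frac{\delta}{3C_2}$, and let $\epsilon\leq\epsilon_0$. If $H\geq1$, then \eqref{eq:gain} gives $\Delta(\Gamma)\leq\delta H$, so that $\Gamma$ realises $\cA_S(2\Lambda,\sqrt d,\delta)$. In all cases, therefore, $H\leq H^*$.

Part (a) now follows from \eqref{eq:contacts} and \eqref{eq:Hstar}, and part (c) from \eqref{eq:gain} and \eqref{eq:Hstar}. For part (b) we may assume that $t\geq2^J$. If some $z\in\cC$ is at distance at least $t$ from both $x$ and $y$, then \eqref{eq:cover} with $j=\lfloor\log_2t\rfloor$ shows that $S$ has a point of level at least $j$. Hence $H^*\geq\lfloor\log_2t\rfloor$, and \eqref{eq:Hstar} applies once more.
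\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:column}]
The set $\Sigma=\Z e_1$ satisfies \eqref{eq:growth} with $m=1$ and $C_\Sigma=3$, and $1<(d-1)/4$ when $d\geq6$. By Theorem~\ref{thm:thin}(c), for all $\epsilon\leq\epsilon_0$,
\begin{equation}
\mu(0)-\mu(\epsilon)=\lim_{n\to\infty}\frac1n\,\E\big[T(0,ne_1)-T_\epsilon(0,ne_1)\big]=0.
\end{equation}
Thus $\epsilon_c\geq\epsilon_0>0$. On the other hand, $\mu(0)\geq1$, while the straight path along the column shows that $\mu(\epsilon)\leq(1-\epsilon)\Lambda$. Hence $\epsilon_c\leq1-1/\Lambda<1$.
\end{proof}

\end{document}
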